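\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\mo}{\mathcal O}
\newcommand{\plra}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{cor}[lemm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemm]{Remark}

\begin{document}

\title{On non-ruled intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for large $r$, a very general intersection of $r$ quadrics of positive dimension at most $r^{1.386}$ is not ruled. Moreover, all its unirulings have even degree and it is not stably birational to any variety of smaller dimension.
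\end{abstract}

\maketitle

\section*{Introduction}

The classical tool for the birational study of an intersection $X\subset\PP_{d+r}$ of $r$ quadrics is projection from a linear space $\Pi\subset X$. Suppose that the pair $(X,\Pi)$ is general. If $\dim\Pi=r-2$, then the span of $\Pi$ and a general point of $X$ lies on exactly one quadric of the system, and $X$ becomes birational to a quadric bundle over $\PP_{r-1}$ (see \cite{beauville}). For a web of quadrics in $\PP_7$ the fibers are pairs of points, and one obtains the map onto the double octic studied by Micha{\l}ek \cite{michalek} and by Cynk and Rams \cite{cynkrams}. If $\dim\Pi=r-1$, then the projection is birational onto $\PP_d$. For $r\ge2$, a general $X$ contains such a space as soon as $d\ge r(r+1)/2-1$ (see \cite{dm}).

One would like to know what happens below this quadratic bound. For three quadrics the very general member is not stably rational there, by the work of Hassett, Pirutka and Tschinkel \cite{ht}, \cite{hpt}. For arbitrary $r\ge3$, Nicaise and Ottem \cite[Cor.~7.8]{no} proved stable irrationality when $d\le r+1$, and Lange and Zhang \cite{lz} excluded retract rationality for $4\le d\le r+1$. Recently Ottem \cite{ottem} reached $d\le r+2$ for $r\ge4$, starting from webs of quadrics in $\PP_{10}$ that contain a plane. Since $-K_X=\mo_X(d+1-r)$, these results concern Fano index at most three. They do not exclude that $X$ is ruled, i.e.\ birational to a product $B\times\PP_1$. The theorems of Hotchkiss \cite{hotchkiss} and of B\"ohning, von Bothmer, Pirutka and Zhang \cite{bbpz} hold in every dimension, but they need an equation of degree at least four.

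In this paper we fix a real number
$$
1<\gamma<\frac{\log12}{\log6}=1.3868\ldots
$$
and show (Thm~\ref{thm-main}) that, for all sufficiently large $r$, a very general intersection $X$ of $r$ quadrics of dimension $1\le d\le r^\gamma$ has the following properties:
\begin{itemize}
\item[a)] every dominant map $B\times\PP_1\plra X$ with $\dim B=d-1$ has even degree, so $X$ is not ruled;
\item[b)] $X$ is neither retract rational nor stably birational to a variety of smaller dimension.
\end{itemize}
Thus the ratio of the Fano index to the dimension of a non-ruled intersection of quadrics can be arbitrarily close to $1$. We do not reach the quadratic bound, and we obtain nothing new for small $r$.

We degenerate $X$ to an intersection of quadrics with a component birational to a quadric bundle over a Calabi--Yau manifold. Rational curves through the generic point of that component lie in the generic fiber, and we apply a theorem of Karpenko and Merkurjev \cite{km} to the fiber. Proving non-ruledness by degeneration is the strategy of Koll\'ar \cite{kollar}, and Totaro \cite{totaro} used \cite{km} to show that quadrics of first Witt index one are not ruled. Quadric bundles occur as special fibers, or as their components, in \cite{schreieder}, \cite{hotchkiss}, \cite{bbpz}. The main difficulty in our case is to obtain from $r$ quadrics an anisotropic form of rank much larger than $r$. We do this by grading the variables with a lattice, so that many groups of variables share the same equations.

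The paper has four sections. In Sect.~\ref{sect-forms} we reduce the construction of the anisotropic form to a problem on sums of lattice points, which we solve in Sect.~\ref{sect-lattice}. Sect.~\ref{sect-bundle} deals with the quadric bundle. The degeneration argument and the main theorem are in Sect.~\ref{sect-general}.

\smallskip
\noindent
{\em Convention:} All fields have characteristic zero and varieties are integral. The base field is $\CC$ unless another one is named. An intersection of quadrics is called very general if the coefficients of its equations are algebraically independent over $\QQ$.

\section{Anisotropic forms and graded systems of quadrics} \label{sect-forms}

Let $V$ be a complex vector space of dimension $n+\rho$. Consider quadratic forms $q_1,\ldots,q_k$ on $V$, some of which may vanish, and bilinear forms $b_1,\ldots,b_\rho$ on $\CC^k\times V$. We call these data an {\em anisotropic system of type $(k,\rho,n)$} if the following holds over the field $\CC(z_1,\ldots,z_k)$:

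\medskip
\noindent
{\bf [A1]:} {\sl the linear forms $b_1(z,\cdot),\ldots,b_\rho(z,\cdot)$ are independent,}

\noindent
{\bf [A2]:} {\sl the restriction $\varphi$ of $\sum z_iq_i$ to their common kernel is anisotropic.}

\medskip
\noindent
The form $\varphi$ has rank $n$. We look for systems with $n$ much larger than $k+\rho$.

\begin{rem} \label{rem-smaller}
A system of type $(k,\rho,n)$ yields one of type $(k,\rho,n')$ for each $1\le n'\le n$. Indeed, choose a basis of $V$ and keep $n'+\rho$ of its vectors, including $\rho$ that give a nonzero maximal minor in [A1].
\end{rem}

We need two known facts. The first is the usual specialization argument.

\begin{lemm} \label{lem-regular}
A quadratic form on a free module over a regular local ring that is anisotropic over the residue field is anisotropic over the field of fractions.
\end{lemm}
\begin{proof}
We can assume that the ring is not a field. The order of vanishing at the closed point is then a discrete valuation. Its residue field is purely transcendental over that of the ring, so the form is anisotropic over it. A nontrivial zero over the field of fractions could be rescaled and reduced to a nontrivial zero over this residue field.
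\end{proof}

The second is a case of the Amer--Brumer theorem for zero-cycles of Colliot-Th\'el\`ene and Levine \cite{ctl}. We give a direct proof.

\begin{lemm} \label{lem-nobase}
If quadratic forms $q_1,\ldots,q_l$ on a complex vector space $K\ne0$ have no common nontrivial zero, then $\sum t_iq_i$ is anisotropic over $\CC(t_1,\ldots,t_l)$.
\end{lemm}
\begin{proof}
The case $l=1$ is clear. If the claim fails for some $l\geq2$, then the form has a zero already over $\CC(\PP_{l-1})$, which defines a rational map $\PP_{l-1}\plra\PP(K)$. Let $\Gamma$ be the closure of its graph, and let $h$, $H$ be the pullbacks to $\Gamma$ of the two hyperplane classes. Put $\mathcal E:=\ker(\mo_\Gamma^{\oplus l}\to\mo_\Gamma(h))$, where the map is given by $t_1,\ldots,t_l$. Then $(q_1,\ldots,q_l)$ is a nowhere vanishing section of the rank-$(l-1)$ bundle $\mathcal E(2H)$. This is impossible, because
$$
\deg c_{l-1}(\mathcal E(2H))\equiv \deg h^{l-1}=1 \pmod 2. \qedhere
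$$
\end{proof}

Let $\Lambda\subset\RR^m$ be a lattice. For each of the $2^m$ cosets $S\in\frac12\Lambda/\Lambda$ let $A_S\subset S$ be a finite set. Observe that $A_S+A_S\subset\Lambda$. Suppose that an integer $\alpha\ge1$, a finitely supported function $\nu:\Lambda\to\ZZ_{\ge0}$ and a finite set $W\subset\Lambda$ satisfy the conditions

\medskip
\noindent
{\bf [B1]:} {\sl if $A\subset A_S$ and $\#A>\alpha$, then $\sum_{c\in A+A}\nu(c)\ge\#A$,}

\noindent
{\bf [B2]:} {\sl for each $S$ there is $a_S\in S$ such that $A_S\subset a_S+W$.}

\begin{prop} \label{prop-graded}
If {\rm [B1]}, {\rm [B2]} hold and $\sum_S\#A_S>2^m\alpha$, then there exists an anisotropic system of type $(k,\rho,n)$ with
$$
k=\sum_c\nu(c)+\#W,\qquad \rho\le2^m\alpha,\qquad n\ge\sum_S\#A_S-2^m\alpha.
$$
\end{prop}
\begin{proof}
Discard the cosets with $\#A_S\le\alpha$. For each remaining $S$ let $V_S$ be the vector space with coordinates $y_a$, $a\in A_S$, and put $V:=\bigoplus V_S$. For $c\in\Lambda$ and $1\le i\le\nu(c)$ define
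$$
q_{c,i}:=\sum_S\ \sum_{a,a'\in A_S,\ a+a'=c}\lambda^{(i)}_{a,a'}\,y_ay_{a'},
$$
with general complex coefficients $\lambda^{(i)}_{a,a'}$.

Fix $A\subset A_S$ with $\#A>\alpha$. The points of $\PP(V_S)$ whose nonzero coordinates are exactly those indexed by $A$ form a variety of dimension $\#A-1$. For $c\in A+A$, the vanishing of $q_{c,i}$ at such a point is a nontrivial linear condition on the coefficients of $q_{c,i}$. By [B1] we get at least $\#A$ independent conditions, so for general coefficients none of these points is a common zero. Thus the common zeros of the forms $q_{c,i}$ in $V_S$ lie in the union of the coordinate subspaces of dimension $\alpha$. Choose general linear forms
$$
l_{S,j}=\sum_{a\in A_S}\kappa_{j,a}\,y_a,\qquad j=1,\ldots,\alpha.
$$
Their common kernel $K_S\subset V_S$ meets those subspaces only in the origin. By Lemma~\ref{lem-nobase} the form
$$
\varphi_S:=\sum_{c,i}t_{c,i}\,q_{c,i}|_{K_S}
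$$
is anisotropic over the field $\CC(t)$ generated by the indeterminates $t_{c,i}$.

We take $k$ parameters: $z_{c,i}$, to which we attach the form $q_{c,i}$, and $z_w$ for $w\in W$, to which we attach the zero form. Using [B2] we put
$$
b_{S,j}(z,y):=\sum_{a\in A_S}\kappa_{j,a}\,z_{a-a_S}\,y_a.
$$
The numbers $k,\rho,n$ are as claimed. It suffices to verify [A1] and [A2] at one field-valued point of $\Spec\CC[z]$. Indeed, the common kernel of the forms $b_{S,j}$ is then a vector bundle near that point, and Lemma~\ref{lem-regular} applies.

Let $L$ be the field of fractions of the group algebra $\CC(t)[\Lambda]$, whose monomials we denote by $u^c$. Consider the $L$-point
$$
z_{c,i}=u^c\,t_{c,i},\qquad z_w=u^w,
$$
and the coordinates $y'_a:=u^{a-a_S}y_a$ for $a\in A_S$. We have $b_{S,j}(z,y)=l_{S,j}(y')$, which gives [A1]. Moreover, $u^{a+a'}y_ay_{a'}=u^{2a_S}y'_ay'_{a'}$, so the form in [A2] becomes the orthogonal sum of the forms $u^{2a_S}\varphi_S$.

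Fix a total order on the group $\Lambda$. If a nonzero vector $v_S\in K_S\otimes\CC(t)[\Lambda]$ has lowest exponent $e_S$, then $u^{2a_S}\varphi_S(v_S)$ has lowest exponent $2a_S+2e_S$, because $\varphi_S$ is anisotropic. For distinct cosets $S$ these exponents are distinct modulo $2\Lambda$. Hence a nonempty sum of such values cannot vanish, and [A2] follows by clearing denominators.
\end{proof}

\section{Choice of the grading} \label{sect-lattice}

In this section we fix $0<\eps<1/10$, assume that $m$ is large in terms of $\eps$, and put
$$
D:=e^{\eps m}.
$$
In particular, $D$ exceeds every polynomial in $m$ that appears below. Balls are closed Euclidean balls in $\RR^m$, and $\omega_m$ is the volume of the unit ball.

We start with a lattice whose points do not cluster. The proof combines two standard tools of coding theory: averaging over lattices defined by a congruence \cite{loeliger}, and the Zyablov--Pinsker count of independent vectors in a ball (compare \cite{zv}).

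\begin{lemm} \label{lem-lattice}
There exists a lattice $\Lambda\subset\RR^m$ of covolume $\omega_m$ such that every ball of radius $\varrho\le4$ contains at most $D\max(1,\varrho)^m$ points of $\Lambda$.
\end{lemm}
\begin{proof}
By Bertrand's postulate there is a real number $M\in[m^2,2m^2]$ such that $\ell:=\omega_mM^m$ is a prime. We have $\ell\ge m^m$. Choose a homomorphism $f:\ZZ^m\to\ZZ/\ell$ uniformly at random. If $f\neq0$, then $\Lambda:=M^{-1}\ker f$ has covolume $\omega_m$.

By a test ball we mean a ball with integral center of norm at most $5M$ and integral radius $R\in[M,5M]$. There are $\exp(O(m\log m))$ of them. Fix one, and put $J:=((R+\sqrt m)/M)^m\geq1$. By comparison of volumes it contains at most $\ell J$ integral points, all of norm at most $10M$.

Let $j:=\lfloor\sqrt m\rfloor$. Any $j$ linearly independent integral points of the ball stay independent modulo $\ell$, since their maximal minors are bounded by $(10M)^j<\ell$. So the expected number of independent $j$-tuples of points of $\ker f$ in the ball is at most $J^j$. On the other hand, a linear subspace of dimension less than $j$ projects injectively to some $j$ coordinates, so it contains at most $(20M+1)^j\le\sqrt D/2$ integral points of the ball. If the ball contains more than $\sqrt DJ$ points of $\ker f$, it therefore contains at least $(\sqrt DJ/2)^j$ independent $j$-tuples of them. By Markov's inequality this has probability at most $(2/\sqrt D)^j$. The sum of these probabilities over all test balls tends to zero. We can thus fix $f\ne0$ such that each test ball contains at most $\sqrt DJ$ points of $\ker f$.

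It suffices to treat $1\le\varrho\le4$. A ball of radius $\varrho M$ that meets $\ker f$ can be translated by an element of $\ker f$ so that it contains the origin. It then lies in a test ball with $R\le\varrho M+\sqrt m$. Hence it contains at most $\sqrt D\,(\varrho+2m^{-3/2})^m\le D\varrho^m$ points of $\ker f$.
\end{proof}

Fix such a lattice. The same bound holds for each of its translates. By averaging over the center, there is a ball of radius $\sqrt3$, with center $x_0$ say, that contains at least $2^m3^{m/2}=12^{m/2}$ points of $\frac12\Lambda$. Let $P_S$ be the set of those points that belong to the coset $S$. Then
\begin{equation} \label{eq-total}
12^{m/2}\le\sum_S\#P_S\le D\cdot12^{m/2}.
\end{equation}
We put
$$
\alpha:=\lceil D^3(3/2)^{m/2}\rceil,\qquad \sigma(c):=|c-2x_0|^2,
$$
and for $c\in\Lambda$ we define
$$
\mu(c):=\Big(\frac6{\max(1,\sigma(c))}\Big)^{m/2}\ \text{ if }\sigma(c)\le12,\qquad \mu(c):=0\ \text{ otherwise}.
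$$

\begin{lemm} \label{lem-mu}
{\rm a)} We have $\sum_c\mu(c)\le6mD\cdot6^{m/2}$.

\noindent
{\rm b)} If $A\subset P_S$ and $\#A>\alpha$, then $\sum_{c\in A+A}\mu(c)\ge D\cdot\#A$.
\end{lemm}
\begin{proof}
a) Cover the support of $\mu$ by the unit ball around $2x_0$ and the shells
$$
e^{(i-1)/m}<|c-2x_0|\le e^{i/m},\qquad 1\le i\le\lceil5m/4\rceil.
$$
By Lemma~\ref{lem-lattice} each of these sets contributes at most $eD\cdot6^{m/2}$.

\noindent
b) Put $s:=\#A$, let $g$ be the barycenter of $A$, and let $v$ be the mean of $|a-g|^2$ over $A$. At most $D(3/2)^{m/2}\le s/m$ points of $A$ satisfy $|a-g|^2\le3/2$. Hence $v\ge\frac32(1-\frac1m)$, and
$$
\frac1{s^2}\sum_{a,a'\in A}\sigma(a+a')=\frac4s\sum_{a\in A}|a-x_0|^2-2v\le9+\frac3m.
$$
By Markov's inequality, at least $s^2/(5m)$ ordered pairs $(a,a')$ satisfy
\begin{equation} \label{eq-good}
\sigma(a+a')\le9+6/m.
\end{equation}

For $c\in A+A$ let $R(c)$ be the number of ordered pairs in $A$ with sum $c$. For such a pair the parallelogram law gives $|a-c/2|^2\le3-\sigma(c)/4$. Thus Lemma~\ref{lem-lattice} yields
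$$
R(c)\le D\max(1,3-\sigma(c)/4)^{m/2}.
$$
Since $x(3-x/4)\le9$ for every real $x$, we have
$$
\max(1,x)\cdot\max(1,3-x/4)\le9+6/m\qquad\text{for }0\le x\le9+6/m.
$$
Consequently, if $c$ is the sum of a pair that satisfies \eqref{eq-good}, then
$$
\frac{\mu(c)}{R(c)}\ge\frac1D\Big(\frac6{9+6/m}\Big)^{m/2}\ge\frac1{2D}\Big(\frac23\Big)^{m/2}.
$$
Summing over the pairs we obtain
$$
\sum_{c\in A+A}\mu(c)=\sum_{a,a'\in A}\frac{\mu(a+a')}{R(a+a')}\ge\frac{s^2}{10mD}\Big(\frac23\Big)^{m/2}\ge\frac{D^2}{10m}\,s\ge Ds. \qedhere
$$
\end{proof}

\begin{prop} \label{prop-systems}
For all large $m$ there exists an anisotropic system of type $(k,\rho,n)$ with
$$
2k+\rho+2\le\big(e^{4\eps}\sqrt6\big)^m,\qquad n\ge\frac{12^{m/2}}{8m}.
$$
\end{prop}
\begin{proof}
Let $\nu(c)$, $c\in\Lambda$, be independent Poisson random variables with means $\mu(c)$. By Lemma~\ref{lem-mu}.a, the inequality
\begin{equation} \label{eq-nu}
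\sum_c\nu(c)\le D^2\cdot6^{m/2}
\end{equation}
fails with probability at most $6m/D$. For $A\subset P_S$ with $s>\alpha$ elements, the variable $N:=\sum_{c\in A+A}\nu(c)$ is Poisson with mean at least $Ds$, by Lemma~\ref{lem-mu}.b. Therefore
$$
\operatorname{Prob}(N<s)\le e^s\,\mathbb E(e^{-N})\le e^{s-Ds/2}.
$$
By \eqref{eq-total}, the probability that $N<s$ for some $S$ and $A$ is at most
$$
\sum_{s\ge1}\big(D\cdot12^{m/2}\,e^{1-D/2}\big)^s,
$$
which tends to zero. We can thus fix $\nu$ that satisfies \eqref{eq-nu} and such that [B1] holds for any subsets $A_S\subset P_S$.

It remains to arrange [B2]. If $P_S\neq\emptyset$, the mean of $|a-a'|^2$ over pairs in $P_S$ is at most $6$. Hence there is $a_S\in P_S$ such that the mean of $|a-a_S|^2$ over $P_S$ is at most $6$. Put
$$
W:=\{w\in\Lambda:|w|^2\le6+1/m\},\qquad A_S:=P_S\cap(a_S+W),
$$
where $a_S\in S$ is arbitrary if $P_S$ is empty. Markov's inequality gives $\#A_S\ge\#P_S/(7m)$, and Lemma~\ref{lem-lattice} gives $\#W\le2D\cdot6^{m/2}$. From Prop.~\ref{prop-graded} we obtain a system with
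$$
k\le2D^2\cdot6^{m/2},\qquad\rho\le2D^3\cdot6^{m/2},\qquad n\ge\frac{12^{m/2}}{7m}-2D^3\cdot6^{m/2}.
$$
Since $e^{3\eps}<\sqrt2$, the claim follows.
\end{proof}

\section{A quadric bundle over a Calabi--Yau manifold} \label{sect-bundle}

We fix an anisotropic system of type $(k,\rho,n)$ with $n\ge2$, and an integer $p\ge k+2$. We put
\begin{equation} \label{eq-rd}
r:=p+\rho+k,\qquad d:=p+n-2.
\end{equation}
Let $Z\subset\PP_{2p-1}$ be a smooth complete intersection of quadrics $g_1,\ldots,g_p$. Its canonical bundle is trivial, so it is not uniruled. We choose the coordinates $z_0,\ldots,z_{2p-1}$ so that $Z$ contains $o:=(1:0:\ldots:0)$ and, in the chart $z_0=1$, the functions $z_1,\ldots,z_{p-1}$ are local parameters on $Z$ at $o$. We identify $z_1,\ldots,z_k$ with the parameters of the system.

The variables $z_0,\ldots,z_{2p-1}$, the coordinates of $y\in V$ and further variables $x_2,\ldots,x_k$ are homogeneous coordinates on $\PP_{d+r}$. Let $X_0\subset\PP_{d+r}$ be the scheme given by the $r$ quadratic equations
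\begin{equation} \label{eq-x0}
\begin{aligned}
g_i(z)&=0 &&(1\le i\le p),\\
b_j(z,y)&=0 &&(1\le j\le\rho),\\
q_i(y)&=z_1x_i &&(2\le i\le k),\\
q_1(y)+z_2x_2+\ldots+z_kx_k&=z_1z_{k+1}.
\end{aligned}
\end{equation}
It may have components of dimension greater than $d$. This will not affect the argument.

Let $Y\subset X_0$ be the open subscheme where $z_0z_1\ne0$ and the forms $b_j(z,\cdot)$ are independent. We put $z_0=1$ and eliminate $x_2,\ldots,x_k$. Then $Y$ becomes the hypersurface
\begin{equation} \label{eq-y}
\varphi(y)=z_1^2z_{k+1}
\end{equation}
in the rank-$n$ vector bundle $\{b_1=\ldots=b_\rho=0\}$ over an open subset of $Z$. That subset is nonempty by [A1]. Put $F:=\CC(Z)$. The generic fiber of $Y\to Z$ is a smooth affine quadric $Q^\circ$ over $F$. Let $Q$ be the smooth projective quadric defined by $\varphi\perp\langle-z_1^2z_{k+1}\rangle$, so that $Q\setminus Q^\circ$ is the quadric $\varphi=0$.

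We denote by $\eta\in X_0$ the generic point of $Q^\circ$. The local ring of $X_0$ at $\eta$ is the field $F(Q)$, of transcendence degree $(p-1)+(n-1)=d$. Hence
\begin{equation} \label{eq-jacobian}
\text{the Jacobian matrix of \eqref{eq-x0} has rank $r$ at $\eta$.}
\end{equation}

We use two theorems on quadratic forms. By Springer's theorem \cite[Cor.~18.5]{ekm}, an anisotropic form stays anisotropic over any extension of odd degree. To state the other one, recall that the first Witt index $i_1(Q')$ of an anisotropic quadric $Q'$ is the Witt index of its form over the function field of $Q'$.

\begin{theo}[{Karpenko, Merkurjev \cite[Thm~3.1]{km}}] \label{thm-km}
Let $Q'$ be an anisotropic projective quadric over a field $F'$, and let $T$ be a complete $F'$-variety all of whose closed points have even degree. If $T$ has a closed point of odd degree over $F'(Q')$, then $\dim T\ge\dim Q'-i_1(Q')+1$.
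\end{theo}

\begin{lemm} \label{lem-witt}
The form $\varphi$ is anisotropic over $F(Q)$. The quadric $Q$ is anisotropic over $F$, and $i_1(Q)=1$.
\end{lemm}
\begin{proof}
Let $Z'$ be the component of $Z\cap\{z_{k+1}=0\}$ through $o$. It is smooth at $o$, and $z_1,\ldots,z_k$ belong to a system of local parameters there. In particular, the bundle in \eqref{eq-y} is defined at the generic point of $Z'$. By homogeneity, the form $\varphi/z_1$ is defined over $F_0:=\CC(z_2/z_1,\ldots,z_k/z_1)$, and by [A2] it is anisotropic over that field. The order of vanishing at $o$ is a valuation of $\CC(Z')$ that is trivial on $F_0$, with residue field purely transcendental over $F_0$. By Lemma~\ref{lem-regular}, $\varphi$ is anisotropic over $\CC(Z')$.

It follows that the value of $\varphi$ on any nonzero vector over $F$ is nonzero and has even order along $Z'$. Since $z_1^2z_{k+1}$ has order one, $Q$ is anisotropic.

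Consider the point $y=0$ of $Y$ over the generic point of $Z'$. By \eqref{eq-y}, its local ring is regular, with residue field $\CC(Z')$ and field of fractions $F(Q)$. Lemma~\ref{lem-regular} shows that $\varphi$ is anisotropic over $F(Q)$. The form of $Q$ has thus an anisotropic subform of codimension one over $F(Q)$, so $i_1(Q)=1$.
\end{proof}

Let $T$ be a projective scheme over a field and let $E$ be an extension of that field. Recall that {\em $R$-equivalence} on $T(E)$ is the equivalence relation generated by $f(0)\sim f(\infty)$ for morphisms $f:\PP_{1,E}\to T$ over the base field. If $T$ is a variety that is not uniruled, and $f(0)$ lies over its generic point, then $f$ is constant over $E$. Otherwise $f$ would spread out to a covering family of rational curves.

\begin{prop} \label{prop-special}
Let $E/F(Q)$ be a finite extension of odd degree, and let $\delta_0\in X_0(E)$ be the point given by the inclusion $F(Q)\subset E$. Then every point of $X_0(E)$ that is $R$-equivalent to $\delta_0$ lies over $\eta$.
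\end{prop}
\begin{proof}
We regard the set $Q^\circ(E)$ of $F$-morphisms $\Spec E\to Q^\circ$ as a subset of $X_0(E)$. It contains $\delta_0$. By Lemma~\ref{lem-witt} and Springer's theorem $\varphi$ is anisotropic over $E$, so
\begin{equation} \label{eq-affine}
Q^\circ(E)=Q(E).
\end{equation}

We claim that $Q^\circ(E)$ is a union of $R$-equivalence classes of $X_0(E)$. Let $f:\PP_{1,E}\to X_0$ satisfy $f(0)\in Q^\circ(E)$. A neighbourhood of $0$ is mapped to $Y$. The induced map to $Z$ is constant, because $Z$ is not uniruled. So $f$ restricts to an $F$-morphism from that neighbourhood to $Q^\circ$, which extends to $\bar f:\PP_{1,E}\to Q$. By \eqref{eq-affine}, $\bar f$ maps a neighbourhood of $\infty$ to $Q^\circ$. It agrees with $f$ there, since $X_0$ is separated. Hence $f(\infty)\in Q^\circ(E)$, as claimed.

Finally, let $x\in Q^\circ(E)$, and let $T\subset Q$ be the closure of its image. Since $Q$ is anisotropic, all closed points of $T$ have even degree over $F$. The point $x$ gives a closed point of odd degree on $T_{F(Q)}$. Thm~\ref{thm-km} and Lemma~\ref{lem-witt} imply $T=Q$, so $x$ lies over $\eta$.
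\end{proof}

\section{The very general intersection of quadrics} \label{sect-general}

For a projective variety $X$ over an algebraically closed field we consider the following condition:

\medskip
\noindent
{\bf [R]:} {\sl for every extension $E$ of odd degree of the function field of $X$, all points of $X(E)$ that are $R$-equivalent to the tautological point $\delta\in X(E)$ lie over the generic point of $X$.}

\medskip
\noindent
It holds for every variety that is not uniruled.

\begin{prop} \label{prop-deform}
Let $r$ and $d$ be as in \eqref{eq-rd}. Then a very general intersection of $r$ quadrics in $\PP_{d+r}$ satisfies {\rm [R]}.
\end{prop}
\begin{proof}
Let $f_1,\ldots,f_r$ be the equations \eqref{eq-x0}. Choose complex quadrics $h_1,\ldots,h_r$ whose coefficients are algebraically independent over the field generated by the coefficients of the $f_i$. Let $\mathcal X$ be the subscheme of $\PP_{d+r}$ over $\CC[[\tau]]$ defined by the quadrics $f_i+\tau h_i$. Their coefficients are algebraically independent over $\QQ$. The algebraic closure of $\CC((\tau))$ has the cardinality of the continuum. So there is an isomorphism of $\CC$ with that field which takes any given very general intersection to the geometric generic fiber of $\mathcal X$. It suffices to prove [R] for the latter.

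An extension of odd degree of its function field and a chain of rational curves over this extension are defined over $L:=\CC((\tau^{1/e}))$ for some $e$. We replace $\mathcal X$ by its base change to $\CC[[\tau^{1/e}]]$. We then have an extension $E$ of odd degree of $L(\mathcal X_L)$ and a point $x\in\mathcal X_L(E)$ that is $R$-equivalent to $\delta$. We must show that $x$ lies over the generic point of $\mathcal X_L$.

By \eqref{eq-jacobian}, $\mathcal X$ is smooth over the base at $\eta$. Hence $\mo_{\mathcal X,\eta}$ is a discrete valuation ring with uniformizer $\tau^{1/e}$, residue field $F(Q)$ and field of fractions $L(\mathcal X_L)$. The degree of $E$ is the sum, over the extensions of the valuation, of the products of ramification index and residue degree. So one of these extensions has a valuation ring $\mathcal A\subset E$ whose residue field $E_0$ has odd degree over $F(Q)$. By properness every point of $\mathcal X_L(E)$ specializes to a point of $X_0(E_0)$, and $\delta$ specializes to the point $\delta_0$ of Prop.~\ref{prop-special}.

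Specialization preserves $R$-equivalence. This is due to Koll\'ar and Madore (see \cite[\S6]{ct}), and we recall the proof. A morphism $\PP_{1,E}\to\mathcal X$ extends to a regular surface obtained from $\PP_{1,\mathcal A}$ by blowing up closed points. The reduced geometric special fiber of that surface is a tree of smooth rational curves, and the sections $0$ and $\infty$ meet it in smooth $E_0$-points. The Galois group fixes each component and each node of the unique chain that joins these points. So the chain consists of projective lines over $E_0$ meeting in $E_0$-points, and it maps to $X_0$.

Prop.~\ref{prop-special} now shows that the specialization of $x$ lies over $\eta$. The only point of $\mathcal X_L$ that specializes to $\eta$ is the generic one, which completes the proof.
\end{proof}

We can now prove the main result.

\begin{theo} \label{thm-main}
Let $1<\gamma<\log12/\log6$. There exists $r_0$ such that, for all $r\ge r_0$ and $1\le d\le r^\gamma$, a very general intersection $X\subset\PP_{d+r}$ of $r$ quadrics satisfies {\rm [R]} and has the following properties.
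\begin{itemize}
\item[a)] Every dominant rational map $B\times\PP_1\plra X$, where $\dim B=d-1$, has even degree. In particular, $X$ is not ruled.
\item[b)] The identity of $X$ is not a composition of rational maps $X\plra B\times\PP_N\plra X$ with $\dim B<d$. In particular, $X$ is not retract rational, and it is not stably birational to any variety of smaller dimension.
\end{itemize}
\end{theo}
\begin{proof}
If $d<r$, then $K_X=\mo_X(r-d-1)$ is effective, so $X$ is not uniruled and [R] holds. Assume that $r\le d\le r^\gamma$. Choose $0<\eps<1/10$ such that $\theta:=e^{4\eps}\sqrt6$ satisfies $\theta^\gamma<\sqrt{12}$. Let $m$ be the largest integer with $\theta^m\le r$. For large $r$, Prop.~\ref{prop-systems} gives an anisotropic system of type $(k,\rho,n)$ with
$$
2k+\rho+2\le r,\qquad n\ge\frac{12^{m/2}}{8m}\ge\theta^{\gamma(m+1)}>r^\gamma\ge d.
$$
Put $p:=r-k-\rho$ and $n':=d-p+2$. Then $p\ge k+2$ and $2\le n'\le n$. By Remark~\ref{rem-smaller} there is a system of type $(k,\rho,n')$. For this system and this $p$, the numbers \eqref{eq-rd} are our $r$ and $d$. Thus [R] follows from Prop.~\ref{prop-deform}.

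\noindent
a) Suppose that the degree is odd. Then $E:=\CC(B)(s)$ is an extension of odd degree of $\CC(X)$. The map defines a morphism $f:\PP_{1,\CC(B)}\to X$. After base change to $E$, it joins $\delta=f(s)$ to $f(0)$. The latter point factors through $\Spec\CC(B)$, so it does not lie over the generic point of $X$. This contradicts [R].

\noindent
b) Suppose that $\operatorname{id}_X=g\circ(h_1,h_2)$, where $g$ is defined at the image of the generic point of $X$. Put $E:=\CC(X)$. The rational map $g(h_1(\delta),\cdot):\PP_{N,E}\plra X$ is defined at $h_2(\delta)$, hence also at some point $\beta\in\PP_N(\CC)$. By restricting it to a line through these two points, if they are distinct, we see that $\delta$ is $R$-equivalent to $g(h_1(\delta),\beta)$. The latter lies in the image of $B\times\{\beta\}$, which has dimension less than $d$. This contradicts [R].

Retract rationality is the case where $B$ is a point. A birational map $X\times\PP_l\plra B\times\PP_N$, restricted to $X\times\{t\}$ for a general $t$, also gives a factorization of the identity. This proves the last assertion.
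\end{proof}

\begin{cor}
For every $C>1$ and all sufficiently large $r$, a very general intersection of $r$ quadrics of positive dimension at most $Cr$ is not ruled. There are non-ruled Fano intersections of quadrics of every sufficiently large dimension $d$ with index at least $d-d^{\,0.73}$.
\end{cor}
\begin{proof}
The first claim is immediate. For the second take $r=\lceil d^{\,0.73}\rceil$ and $\gamma=1.386$. Then $d\le r^\gamma$, and the index is $d+1-r$.
\end{proof}

\noindent
{\sl Final remarks:} a) Thm~\ref{thm-main} holds, with the same $r_0$, for very general complete intersections of $r$ hypersurfaces of any degrees at least two. One multiplies the equations \eqref{eq-x0} by powers of $z_0$. This leaves the open subscheme $Y$ unchanged, and nothing else about $X_0$ was used.

\noindent
b) The exponent enters only through Prop.~\ref{prop-systems}. Any construction of anisotropic systems with larger $n$, for given $k+\rho$, would extend the range of Thm~\ref{thm-main}. By the rationality construction recalled in the introduction, the exponent cannot exceed $2$. We do not know whether a very general intersection of $r$ quadrics is non-ruled whenever it contains no $\PP_{r-1}$.

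\end{document}
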